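# The Dembowski–Ostrom conjecture for fields of order p², and for monomials in large characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every planar function on $\mathbb F_{p^2}$ is equivalent to $x^2$, and that the parabola is the only abelian $(p^2,p^2,p^2,1)$ relative difference set for odd $p$. Consequently, every projective plane of order $p^2$ with an abelian collineation group of order $p^4$ is a translation plane or the dual of one. We also prove the Dembowski–Ostrom conjecture for monomials over $\mathbb F_{p^n}$ for every $n$ and all sufficiently large $p$, depending on $n$.

## 1. Introduction

Dembowski and Piper [DP] sorted the large abelian collineation groups of a projective plane of order $q$ into a few types. If the group has order $q(q-1)$ or $q^2$, then $q$ is a prime power [JR, BJS]. Low and Schmidt [LS] recently completed the first case by showing that the plane is Desarguesian. This paper concerns the second case. Like [LS], it starts from the factorization of character values in cyclotomic integer rings.

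By [DP], a plane of order $q$ with an abelian collineation group $G$ of order $q^2$ is a translation plane, a dual translation plane, or the plane of a *$(q,q,q,1)$ relative difference set*. The latter is a set $D\subset G$ satisfying
$$DD^{(-1)}=q+G-N \tag{1}$$
in $\mathbb Z[G]$, for a subgroup $N$ of order $q$. The affine points of its plane are the elements of $G$, and the affine lines are the translates of $D$ and of $N$.

If $G$ is elementary abelian, then $D$ is the graph of a *planar function*. This is a map $F:\mathbb F_q\to\mathbb F_q$ such that $x\mapsto F(x+a)-F(x)$ is bijective for every $a\ne0$. Here $q=p^n$ must be odd. Call $F$ *quadratic* if it has degree at most $2$ as a polynomial map $\mathbb F_p^n\to\mathbb F_p^n$. The main question about planar functions goes back to [DO], from 1968.

**Dembowski–Ostrom conjecture.** For $p\ge5$, every planar function on $\mathbb F_{p^n}$ is quadratic.

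The restriction on $p$ is needed because of the Coulter–Matthews monomials in characteristic $3$ [CM].

### Previous results

See [BB] and [Pal] for recent accounts.

* For arbitrary functions, the conjecture was known only for $n=1$. This was proved in 1989–90 by Gluck [Gl], Hiramine [Hi], and Rónyai and Szőnyi [RS].
* For monomials, it was known for $n=1$ [Jo], $n=2$ [Co], $n=3$ [BCV] and $n=4$ [CL]. Beierle and Beyne [BB] proved it when $n$ is a power of $2$ and $p>5$.
* Zieve [Zi] classified, for fixed $p$, the monomials that are planar over infinitely many fields $\mathbb F_{p^n}$.

### New results

The first theorem settles $n=2$ for arbitrary functions.

**Theorem A.** Let $p$ be an odd prime and let $D$ be a $(p^2,p^2,p^2,1)$ relative difference set in an abelian group $G$. Then some isomorphism $G\to\mathbb F_{p^2}\times\mathbb F_{p^2}$ maps a translate of $D$ onto $\{(x,x^2):x\in\mathbb F_{p^2}\}$, and the plane of $D$ is Desarguesian. Every planar function on $\mathbb F_{p^2}$ has the form
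$$F(x)=L_1\big(L_2(x)^2\big)+L_3(x)+c,$$
where the $L_i$ are $\mathbb F_p$-linear and $L_1,L_2$ are bijective.

Together with [DP] and the uniqueness of the plane of order $4$, this gives the following.

**Corollary.** For every prime $p$, a projective plane of order $p^2$ with an abelian collineation group of order $p^4$ is a translation plane or a dual translation plane.

The possible groups $G$ were studied by Ma and Pott [MP]. We claim no novelty for the fact that $G$ is elementary abelian, but we include a short proof.

The second theorem applies in every degree $n$.

**Theorem B.** For every $n\ge1$ there is a number $p_0(n)$ such that the following holds for all primes $p>p_0(n)$. The monomial $x^d$ is planar on $\mathbb F_{p^n}$ if and only if
$$d\equiv p^i+p^j \pmod{p^n-1}$$
for some $i,j\ge 0$ with $n/\gcd(n,i-j)$ odd.

The proof of Theorem B uses compactness, and we give no explicit value of $p_0(n)$. The conjecture for arbitrary functions remains open for $n\ge3$.

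Section 2 proves Theorem A. Sections 3 and 4 prove Theorem B and do not depend on Section 2.

## 2. Order p²

We use three standard facts. Let $p$ be odd and let $\xi\neq1$ be a root of unity of $p$-power order.

**(F1)** If $z\in\mathbb Z[\xi]$ and $z\bar z=p^2$, then $z=\pm p\xi^j$ for some $j$, and the sign is unique. Indeed, only one prime ideal lies above $p$, so $z/p$ is an algebraic integer. All its conjugates have absolute value $1$, so it is a root of unity by Kronecker's theorem.

**(F2)** If $\sum_{z\in\langle\xi\rangle}c_z z=0$ with $c_z\in\mathbb Z$, then $c_z$ depends only on $z^p$. This follows from the form of the cyclotomic polynomial.

**(F3)** (Barlotti [Ba], Panella [Pan].) A set of $p^2+1$ points of $\mathrm{PG}(3,p)$, no three of which are collinear, is an elliptic quadric.

Gluck [Gl] treated prime fields by combining the arithmetic of character sums with Segre's theorem on ovals. In two variables, the sign in (F1) plays the key role: a single minus sign produces an ovoid.

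### 2.1 Bent functions with a negative sign

Let $\zeta=e^{2\pi i/p}$ and $V=\mathbb F_p^2$. For $f:V\to\mathbb F_p$ and a linear form $u$ on $V$, put
$$\hat f(u)=\sum_{x\in V}\zeta^{f(x)+u(x)}.$$
The function $f$ is *bent* if $|\hat f(u)|=p$ for all $u$. By (F1), we can then write $\hat f(u)=\epsilon(u)\,p\,\zeta^{\phi(u)}$ with $\epsilon(u)=\pm1$.

**Lemma 1.** If $f$ is bent and $\epsilon(u)=-1$ for some $u$, then $f$ is a polynomial of degree at most $2$.

*Proof.* Let $u$ and $v\ne0$ be linear forms, and let $c\in\mathbb F_p$. Orthogonality gives
$$\sum_{x:\,v(x)=c}\zeta^{f(x)+u(x)}=\frac1p\sum_{t\in\mathbb F_p}\zeta^{-ct}\hat f(u+tv)=\sum_{t\in\mathbb F_p}\epsilon(u+tv)\,\zeta^{\phi(u+tv)-ct}. \tag{2}$$
Reducing modulo $1-\zeta$ shows that $p$ divides $\sum_t\epsilon(u+tv)$. This sum is odd and lies in $[-p,p]$, so it equals $\pm p$. Thus $\epsilon$ is constant on every line of the dual space, and so it is identically $-1$.

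Now (2) says that a sum of $2p$ powers of $\zeta$ vanishes. By (F2), each power occurs exactly twice. Hence, for every $u$, the function $f+u$ takes each value at most twice on each affine line of $V$. Therefore the graph of $f$ in $\mathbb F_p^3$ has no three collinear points.

Use homogeneous coordinates $(x_0:x_1:x_2:z)$, and adjoin the point $\infty=(0:0:0:1)$ to the graph. A vertical line meets the graph only once, so there are still no three collinear points. By (F3), the resulting set is an elliptic quadric.

The plane $x_0=0$ meets this quadric only in $\infty$, so it is the tangent plane there. The equation of the quadric therefore has the form $x_0z=g(x_0,x_1,x_2)$ with $g$ a quadratic form. Thus $f(x_1,x_2)=g(1,x_1,x_2)$. ∎

### 2.2 Negative characters

Let $D\subset G$ satisfy (1) with $q=p^2$, and write $G$ multiplicatively. Then $D$ meets each coset of $N$ exactly once.

If $\chi\ne1$ is a character of $G$ that is trivial on $N$, then $\chi(D)=0$. If $\chi$ is nontrivial on $N$, then (1) and (F1) give
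$$\chi(D)=\epsilon_\chi\,p\,\zeta_\chi,$$
where $\epsilon_\chi=\pm1$ and $\zeta_\chi$ is a $p^4$-th root of unity. Call $\chi$ *negative* if it is nontrivial on $N$ and $\epsilon_\chi=-1$.

**Lemma 2.** The negative characters generate the character group of $G$.

*Proof.* Put $D^{(2)}=\sum_{d\in D}d^2$ and
$$Z=pD^{(2)}-D^2\in\mathbb Z[G].$$
The value $\chi(D^{(2)})$ is the image of $\chi(D)$ under the Galois automorphism that squares the $p^4$-th roots of unity. So $\chi(Z)=0$ if $\chi\ne1$ is trivial on $N$, and
$$\chi(Z)=(\epsilon_\chi-1)\,p^2\zeta_\chi^2$$
if $\chi$ is nontrivial on $N$. Thus $\chi(Z)\neq0$ only if $\chi$ is trivial or negative.

Let $g$ lie in the kernel of every negative character. By Fourier inversion, $gZ=Z$.

If $d^2=d_1d_2$ with $d,d_1,d_2\in D$, then $dd_1^{-1}=d_2d^{-1}$, and (1) forces $d_1=d_2=d$. So $Z$ has coefficient $p-1$ at each element of $D^{(2)}$, and its other coefficients are at most $0$. Hence $gD^{(2)}=D^{(2)}$.

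Squaring is an automorphism of $G$, so $hD=D$, where $h^2=g$. Then $h$ has $p^2$ representations as a quotient of elements of $D$. By (1), $h=1$, and so $g=1$. ∎

**Lemma 3.** Every negative character has order $p$.

*Proof.* Let $\chi$ be negative, and let $\mu(z)$ be the number of $d\in D$ with $\chi(d)=z$. Then
$$\sum_z\mu(z)z+p\zeta_\chi=0.$$
By (F2), we have $\mu(z)\ge p$ for each of the $p-1$ roots $z\ne\zeta_\chi$ with $z^p=\zeta_\chi^p$. So $\chi^p$ takes the value $\zeta_\chi^p$ on at least $p^2-p$ of the $p^2$ elements of $D$. A root of unity of odd order has real part greater than $-1$. Therefore
$$\operatorname{Re}\big(\zeta_\chi^{-p}\,\chi^p(D)\big)>(p^2-p)-p\ge p.$$
Every nontrivial character $\psi$ satisfies $|\psi(D)|\le p$. Hence $\chi^p=1$. ∎

### 2.3 Proof of Theorem A

By Lemmas 2 and 3, $G$ is elementary abelian. Write it additively as $V\times N$ with $V\cong N\cong\mathbb F_p^2$. Then $D$ is the graph of a planar function $F:V\to N$.

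Let $\chi(x,y)=\zeta^{u(x)+w(y)}$ be a negative character. Then $w\circ F$ is bent and has sign $-1$ at $u$. By Lemma 1, it has degree at most $2$. By Lemma 2, the forms $w$ that arise in this way span the dual of $N$. So $F$ is quadratic.

What remains is the classical uniqueness of the quadratic example. After subtracting an affine map, we have $F(x)=\beta(x\cdot x)$ for a linear map $\beta:\operatorname{Sym}^2V\to N$. Planarity says that $x\mapsto\beta(a\cdot x)$ is bijective for every $a\ne0$. Hence $\beta$ is onto, and its one-dimensional kernel contains no nonzero product $a\cdot x$.

The kernel is thus spanned by an irreducible binary quadratic form in a basis of $V$. Up to scalars, $\mathrm{GL}(V)$ is transitive on such forms, because $\mathrm{PGL}_2(p)$ is transitive on $\mathbb F_{p^2}\setminus\mathbb F_p$. So $F$ is unique up to $\mathrm{GL}(V)\times\mathrm{GL}(N)$, and it is equivalent to the planar function $x^2$.

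Finally, the map $(x,y)\mapsto(x,y-x^2)$ preserves vertical lines and sends the translates of the parabola to the nonvertical lines of $\mathrm{AG}(2,p^2)$. So the plane is Desarguesian. ∎

## 3. A rigidity theorem for sawtooth inequalities

In Section 4, a sequence of planar monomials with $p\to\infty$ will give a real solution of the inequality (3) below. Here we determine the possible solutions.

Write $\{x\}$ for the fractional part of $x$. For $x\notin\frac12+\mathbb Z$, let $\langle x\rangle\in(-\frac12,\frac12)$ be $x$ minus the nearest integer. This function is odd and jumps by $-1$ at each point of $\frac12+\mathbb Z$.

Let $A$ be a finite cyclic group, written additively. We write elements of the group ring $\mathbb R[A]$ as $S=\sum_{a\in A}S_aX^a$, and we put $\mathbf 1=\sum_aX^a$. Call $S$ *admissible* if $\sum_aS_a=1$ and
$$\sum_{a}\big\langle(S\tau)_a\big\rangle\le\sum_a\{2\tau_a\} \tag{3}$$
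for every $\tau\in\mathbb R[A]$ for which the left side is defined.

**Proposition 4.** Every admissible $S$ has the form
$$S=X^c\,(1-Y+Y^2-\dots+Y^{m-1}),$$
where $Y=X^h$ has odd order $m\ge1$. In particular, all coefficients of $S$ lie in $\{0,\pm1\}$, and $X^{-c}(1+Y)S=2$.

*Proof.* The right side of (3) minus the left side is congruent to $\sum_a\tau_a$ modulo $1$. So (3) implies the stronger inequality
$$\sum_a\big\langle(S\tau)_a\big\rangle\le\sum_a\{2\tau_a\}-\Big\{\sum_a\tau_a\Big\}. \tag{4}$$

Three operations preserve admissibility:

* multiplying $S$ by some $X^c$;
* replacing $A$ by a subgroup containing the support of $S$ (apply (3) to $\tau$ supported on that subgroup);
* taking the image of $S$ in $\mathbb R[A/B]$ for a subgroup $B$ (apply (3) to $\tau$ constant on cosets of $B$, and divide by $|B|$).

We argue by induction on $|A|$, the case $|A|=1$ being trivial. The third operation and the induction hypothesis give:

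$(\ast)$ The sum of the coefficients of $S$ over any coset of a nonzero subgroup lies in $\{0,\pm1\}$.

**Step 1. The multiset of coefficients of $S$ is $\{1\}\sqcup T$, where $T=-T$.**

Take $\tau=tX^0$ in (4). For real $t$ outside a discrete set, we get
$$\sum_a\langle tS_a\rangle\le\{2t\}-\{t\}=\langle t\rangle.$$
Both sides are odd in $t$, so equality holds.

For $v>0$, let $c_v$ be the multiplicity of $v$ among the coefficients minus that of $-v$, decreased by a further $1$ if $v=1$. Then $\sum_vc_v\langle tv\rangle=0$. If some $c_v$ were nonzero, the largest such $v$ would give an uncancelled jump at $t=1/(2v)$. So every $c_v$ is zero.

**Step 2. Every nonzero coefficient of $S$ is an odd integer.**

Fix $t\in(0,\frac12)$ such that $tv+v'/2\notin\frac12+\mathbb Z$ for all coefficients $v\ne0$ and $v'$ of $S$. This excludes only finitely many $t$. Let $u=\frac12+\varepsilon$, with $\varepsilon>0$ sufficiently small. For each $j\in A$, including $j=0$, inequality (4) with $\tau=tX^0+uX^j$ gives
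$$H_j:=\sum_a\langle tS_a+uS_{a-j}\rangle\le(2t+2\varepsilon)-(t+u)=\langle t+u\rangle. \tag{5}$$

When we sum over $j$, each ordered pair of coefficients occurs once. The pairs in $T\times T$ contribute zero, because $T=-T$. Hence
$$\sum_j\big(H_j-\langle t+u\rangle\big)=\sum_{v\in T}\big(\langle t+uv\rangle+\langle tv+u\rangle-\langle t+u\rangle\big). \tag{6}$$

Let $\varepsilon\downarrow0$. A term with $v=0$ contributes $0$. For a pair $\pm v$ with $v\ne0$, we have $\langle\frac12+tv\rangle+\langle\frac12-tv\rangle=0$. So the pair contributes
$$\langle t+v/2\rangle+\langle t-v/2\rangle-(2t-1).$$
This equals $0$ if $v$ is an odd integer. Otherwise it equals $1$ for all sufficiently small $t>0$. By (5), the total in (6) is at most $0$. So every nonzero $v\in T$ is an odd integer, as claimed.

The limit of (6) is now zero for every permitted $t\in(0,\frac12)$. So each inequality (5) becomes an equality in the limit. The terms with $S_a=0$ do not depend on $t$. Thus, for each $j$ and all but finitely many $t\in(0,\frac12)$,
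$$\sum_{a:\,S_a\ne0}\big\langle tS_a+\tfrac12S_{a-j}\big\rangle=t+\text{constant}. \tag{7}$$

For the remaining steps, put
$$s=\max_a|S_a|,\qquad P=\{a:S_a=s\},\qquad M=\{a:S_a=-s\}.$$
By Step 1, $|P|=|M|$ if $s\ge3$, and $|P|=|M|+1$ if $s=1$. If $M$ is empty, then $S=X^c$ and we are done. So assume $M\ne\emptyset$, and put
$$W=\{a\in A:M+a\subseteq P\}.$$

**Step 3. We have $P\subseteq M-W$. Moreover, there are weights $\lambda_a\ge0$ $(a\in W)$ with sum $1$ such that**
$$S_x+\sum_{a\in W}\lambda_aS_{x+a}\ge0\qquad\text{for all }x\in A. \tag{8}$$

Let $\delta\in\mathbb R[A]$ have nonnegative coefficients, with $(S\delta)_k\ne0$ for all $k\in P\cup M$. Apply (3) to $\tau=\frac1{2s}X^0+\varepsilon\delta$ and let $\varepsilon\downarrow0$. This gives
$$\frac1{2s}\sum_{|S_a|<s}S_a-\frac12\sum_{k\in P\cup M}\operatorname{sgn}(S\delta)_k\le\Big\{\frac1s\Big\}.$$
The first sum is $0$ if $s=1$, and it is $1$ if $s\ge3$. The second sum is an integer. In both cases it follows that
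$$\sum_{k\in P\cup M}\operatorname{sgn}(S\delta)_k\ge0. \tag{9}$$

Fix $i\in P$. No $\delta\ge0$ can satisfy $(S\delta)_k<0$ for all $k\in M\cup\{i\}$. If one did, we could add a small positive multiple of $\mathbf 1$ to make all $(S\delta)_k$ nonzero. The sum in (9) would then be at most $|P|-|M|-2<0$.

By the minimax theorem for matrix games, there are therefore numbers $\nu_k\ge0$ for $k\in M\cup\{i\}$, not all zero, with
$$\sum_k\nu_kS_{k-j}\ge0\qquad\text{for all }j\in A.$$
Taking $j=0$ gives $\nu_i\ge\sum_{k\in M}\nu_k$. So we may normalize $\nu_i=1$, and then $\sum_{k\in M}\nu_k\le1$. With $x=i-j$, the inequality reads
$$S_x+\sum_{k\in M}\nu_kS_{x+k-i}\ge0.$$

For $x\in M$ we have $S_x=-s$. This forces $\sum_{k\in M}\nu_k=1$, and $x+k-i\in P$ whenever $\nu_k>0$. Thus $k-i\in W$ for each such $k$. This proves both $i\in M-W$ and (8).

**Step 4. We have $s=1$.**

Suppose $s\ge3$, and consider (7) near $t=1/s$. Since $s$ is odd, the term indexed by $a$ jumps there exactly when $S_a=\pm s$ and $S_{a-j}\ne0$. Its jump is $-\operatorname{sgn}S_a$. The jumps must cancel, so
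$$\sum_{a\in(P\cup M)\cap(j+\operatorname{supp}S)}\operatorname{sgn}S_a=0\qquad\text{for every }j\in A. \tag{10}$$

Since $|M|=|P|$, two distinct elements of $W$ would make $M$ invariant under a nonzero translation, contrary to $(\ast)$. So $W$ consists of a single element $h\ne0$. By (8), the numbers
$$e_x=S_x+S_{x+h}$$
are nonnegative integers, and their total is $2$. Their sum over a coset of $\mathbb Zh$ is twice the sum of the coefficients of $S$ on that coset. So the nonzero $e_x$ all lie on one coset $C_0$, on which the coefficients of $S$ sum to $1$. On every other coset, $S_{x+h}=-S_x$.

We claim that $|S_x|\le1$ on $C_0$. There are two cases.

* Suppose one $e_x$ equals $2$. Then $|S|$ is constant on $C_0$, and $S_x+S_{x+h}=2$ shows that this constant is $1$.
* Suppose two of the $e_x$ equal $1$. They cut the cycle $C_0$ into two arcs, on each of which $|S|$ is constant. At a cut, two coefficients that are zero or odd have sum $1$, so they are $0$ and $1$.

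It follows that $P\cup M$ is a nonempty union of cosets of $\mathbb Zh$, on each of which the signs of $S$ sum to zero. Also, $\operatorname{supp}S$ consists of some full cosets other than $C_0$, together with a subset of $C_0$ of odd size.

Choose $j$ with $j+C_0\subseteq P\cup M$. In (10), the translates of the full cosets contribute zero, while the translate of the odd subset contributes an odd number. This is a contradiction.

**Step 5. $S$ is an alternating progression.**

Now $s=1$ and $|P|=r+1$, where $r=|M|\ge1$. Since $P\subseteq M-W$, the set $W$ contains two distinct elements $a$ and $a+b$. Both $M+a$ and $M+a+b$ lie in $P$, so
$$|(M+b)\setminus M|\le1.$$

By $(\ast)$, $M$ contains no coset of $\mathbb Zb$. Each maximal progression of difference $b$ in $M$ therefore contributes one element to $(M+b)\setminus M$. So $M$ is a single such progression. Then $P=(M+a)\cup(M+a+b)$ is a progression of length $r+1\ge2$. By $(\ast)$ again, $P$ and $M$ lie in the same coset of $\mathbb Zb$.

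After translating and restricting, we may assume that
$$A=\mathbb Z/m,\qquad b=1,\qquad M=\{1,\dots,r\},\qquad P=\{c,\dots,c+r\}.$$
These two intervals are disjoint, so $2r+1\le m$ and $W=\{c-1,c\}$. Therefore
$$P\subseteq M-W=\{1-c,\dots,1-c+r\}.$$
These are proper intervals of the same length, so $2c=1$ in $\mathbb Z/m$. Thus $m$ is odd, $Y=X^c$ has order $m$, and $S=Y(1-Y+\dots+Y^{2r})$.

**Step 6. The progression has full length.**

After a translation, $S=1-Y+\dots+Y^{w-1}$ with $w=2r+1$. Suppose $w<m$, so that $3\le w\le m-2$. Put
$$\gamma=1+Y^2+Y^{w+1}.$$
Apply (3) to $\tau=(\frac12+\varepsilon)\gamma$ and let $\varepsilon\downarrow0$. We obtain
$$\sum_{a:\ (S\gamma)_a\text{ odd}}\operatorname{sgn}(S\gamma)_a\ge0. \tag{11}$$

Before imposing $Y^m=1$, we have
$$S\gamma=\sum_{x=0}^{2w}(-1)^x\mu_xY^x,$$
where $\mu_x=2$ for $2\le x\le w-1$ and for $x=w+1$, and $\mu_x=1$ otherwise. Since $m$ is odd, imposing $Y^m=1$ removes the terms with $x\ge m$ and lowers $\mu_x$ by one for $0\le x\le2w-m$. Note that $2w-m\le w-2$.

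So all coefficients of $S\gamma$ lie in $[-2,2]$. The coefficients $\pm2$ occur exactly at $x=w+1$ and on the nonempty interval
$$\max(2,\,2w-m+1)\le x\le w-1.$$
Both endpoints of this interval are even, so the coefficients $\pm2$ sum to $2+2=4$. All coefficients of $S\gamma$ together sum to $3$. Hence the odd coefficients, each equal to $\pm1$, sum to $-1$. This contradicts (11).

So $w=m$, and the proposition follows. ∎

## 4. Planar monomials

By [CM], the monomial $x^{p^i+p^j}$ is planar on $\mathbb F_{p^n}$, for $p$ odd, exactly when $n/\gcd(n,i-j)$ is odd. To prove Theorem B, it remains to exclude all other exponents for large $p$.

### 4.1 Necessary conditions

Let $x^d$ be planar on $\mathbb F_{p^n}$, and put $Q=p^n-1$. We use three facts.

1. We have $\gcd(d,Q)=2$. Indeed, $(x+1)^d=x^d$ has $\gcd(d,Q)-1$ solutions, and planarity requires exactly one.
2. We have $d\equiv2\pmod{p-1}$. This follows by restricting to $\mathbb F_p$ and using the prime case [Jo].
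3. (Beierle and Beyne [BB], via Stickelberger's theorem.) Let $s_p$ denote the base-$p$ digit sum. If $0<k,k'<Q$ and $k'\equiv dk\pmod Q$, then
$$s_p(k')-s_p(k)\le n(p-1)/2.$$

Let $A=\mathbb Z/n$ and $\mathbb T=\mathbb R/\mathbb Z$. For $x\in\mathbb T^A$, put $|x|=\sum_a\{x_a\}$. For an integer $k$, put
$$\theta(k)=\big(p^ak/Q\big)_{a\in A}\in\mathbb T^A.$$
If $Q\nmid k$, then all coordinates of $\theta(k)$ are nonzero and $|\theta(-k)|=n-|\theta(k)|$. For $0\le k<Q$, multiplication by $p$ modulo $Q$ rotates the digits of $k$. Summing over the rotations gives $s_p(k)=(p-1)|\theta(k)|$.

Fact 3 therefore says that the finite group
$$\Gamma_p=\big\{(\theta(k),\theta(-dk)):k\in\mathbb Z\big\}\subset\mathbb T^A\times\mathbb T^A$$
is disjoint from the open set
$$U=\big\{(x,y):\text{all coordinates are nonzero and }|x|+|y|<n/2\big\}.$$
The set $U$ does not depend on $p$. The group $\Gamma_p$ is invariant under the simultaneous cyclic shift of both factors, which corresponds to $k\mapsto pk$.

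### 4.2 Proof of Theorem B

Fix $n$. Suppose that for infinitely many primes $p$ there is a planar exponent $d=d_p$ that is not congruent to any $p^i+p^j$ modulo $Q$.

**The limit group.** We pass to a limit of the groups $\Gamma_p$. This way of studying subgroups of a torus that avoid an open set is in the spirit of Lawrence [La].

Let $L_p\subset\mathbb Z^{2n}$ be the annihilator of $\Gamma_p$. By a diagonal argument, pass to a subsequence along which every $z\in\mathbb Z^{2n}$ is eventually inside $L_p$ or eventually outside it. The vectors of the first kind form a shift-invariant subgroup $L$. Let $\Gamma\subset\mathbb T^{2n}$ be the closed subgroup with annihilator $L$. Every limit of points $\gamma_p\in\Gamma_p$ lies in $\Gamma$.

The Fourier transform of the Haar probability measure of $\Gamma_p$ is the indicator function of $L_p$. So these measures converge weakly to the Haar measure of $\Gamma$. Since $U$ is open, it has measure zero in the limit too. Hence
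$$\Gamma\cap U=\emptyset.$$

Let $E\subset\mathbb R[A]\oplus\mathbb R[A]$ be the real orthogonal complement of $L$. It is an $\mathbb R[A]$-submodule, and its image in the torus lies in $\Gamma$. Every integer vector orthogonal to $E$ has a positive multiple in $L$.

Taking $k$ to be a multiple of $Q/(p-1)$ and using Fact 2 shows that $(t\mathbf 1,-2t\mathbf 1)\in\Gamma_p$ whenever $(p-1)t\in\mathbb Z$. In the limit,
$$(t\mathbf 1,-2t\mathbf 1)\in\Gamma\qquad\text{for all }t\in\mathbb R. \tag{12}$$
In particular, $(\mathbf 1,-2\cdot\mathbf 1)\in E$ and $(\frac12\mathbf 1,0)\in\Gamma$.

**The second projection of $E$ is onto.** Suppose not. Since $E$ is a rational subspace, $L$ then contains a vector $(0,z)$ with $z\ne0$. By Fact 1, $Q$ divides $2\sum_{a=0}^{n-1}z_ap^a$ for all large $p$ in our sequence. But for large $p$, this integer is nonzero and smaller than $Q$ in absolute value, a contradiction.

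**Applying Proposition 4.** Let $E_0$ be the kernel of the second projection on $E$. By Maschke's theorem, $E_0$ has an invariant complement in $E$ containing the invariant vector $(\mathbf 1,-2\cdot\mathbf 1)$. This complement is the graph of an $\mathbb R[A]$-linear map. So there is $S\in\mathbb R[A]$ with
$$\sum_aS_a=1,\qquad(-S\tau,2\tau)\in E\quad\text{for all }\tau\in\mathbb R[A]. \tag{13}$$

We claim that every $S$ satisfying (13) is admissible. The point $(\frac12\mathbf 1-S\tau,\,2\tau)$ lies in $\Gamma$, and therefore outside $U$. If all its coordinates are nonzero in $\mathbb T$, this means
$$\sum_a\Big(\frac12-\big\langle(S\tau)_a\big\rangle\Big)+\sum_a\{2\tau_a\}\ge\frac n2,$$
which is (3). If some $2\tau_a$ is an integer, replace $\tau$ by $\tau+\varepsilon\mathbf 1$ and let $\varepsilon\downarrow0$. This proves the claim.

Next we show that $E_0=0$. Let $(z,0)\in E_0$. If $\sum_az_a\ne0$, averaging over shifts gives $(\mathbf 1,0)\in E$. Then $(\mathbf 1,\mathbf 1)\in E$, and its small positive multiples lie in $U$, which is impossible. So $\sum_az_a=0$. Now $S+tz$ satisfies (13) for every real $t$, and so it has integer coefficients by Proposition 4. Hence $z=0$.

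Thus $E=\{(-S\tau,2\tau):\tau\in\mathbb R[A]\}$. By Proposition 4, there are $i,j\in\{0,\dots,n-1\}$, possibly equal, with $(X^{-i}+X^{-j})S=2$. Every $(x,y)\in E$ therefore satisfies
$$x_i+x_j+y_0=0.$$
Some positive multiple of this relation lies in $L$. Evaluating it at $(\theta(1),\theta(-d))$ gives an integer $r\ge1$, independent of $p$, with
$$r\,(p^i+p^j-d)\equiv0\pmod Q$$
for all large $p$ in our sequence.

**Removing the factor $r$.** Put $\kappa=p^i+p^j-d$. By assumption $Q\nmid\kappa$, so all coordinates of $\theta(\kappa)$ are nonzero. Since $r\theta(\kappa)=0$, we may pass to a subsequence on which $\theta(\kappa)$ is a fixed point $c\in\mathbb T^A$.

As $p\to\infty$, each of $\theta(1)$, $\theta(p^i)$ and $\theta(p^j)$ tends to $0$. So $(\theta(1),\theta(-d))$ tends to $(0,c)$, and both $(0,c)$ and $(0,-c)$ lie in $\Gamma$. Since $|c|+|-c|=n$, one of the two points $c'=\pm c$ has $|c'|\le n/2$.

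By (12), $\Gamma$ contains $(t\mathbf 1,\,c'-2t\mathbf 1)$ for every $t$. For small $t>0$, all coordinates of this point are nonzero, and
$$|t\mathbf 1|+|c'-2t\mathbf 1|=|c'|-nt<n/2.$$
So the point lies in $U$. This contradiction proves Theorem B. ∎

## References

[Ba] A. Barlotti, Un'estensione del teorema di Segre–Kustaanheimo, *Boll. Un. Mat. Ital.* 10 (1955).

[BB] C. Beierle and T. Beyne, A degree bound for planar functions, *Combinatorial Theory* 5(3) (2025); arXiv:2407.04570.

[BCV] E. Bergman, R. S. Coulter and I. Villa, Classifying planar monomials over fields of order a prime cubed, *Finite Fields Appl.* 78 (2022).

[BJS] A. Blokhuis, D. Jungnickel and B. Schmidt, Proof of the prime power conjecture for projective planes of order $n$ with abelian collineation groups of order $n^2$, *Proc. Amer. Math. Soc.* 130 (2002).

[CL] R. S. Coulter and F. Lazebnik, On the classification of planar monomials over fields of square order, *Finite Fields Appl.* 18 (2012).

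[CM] R. S. Coulter and R. W. Matthews, Planar functions and planes of Lenz–Barlotti class II, *Des. Codes Cryptogr.* 10 (1997).

[Co] R. S. Coulter, The classification of planar monomials over fields of prime square order, *Proc. Amer. Math. Soc.* 134 (2006).

[DO] P. Dembowski and T. G. Ostrom, Planes of order $n$ with collineation groups of order $n^2$, *Math. Z.* 103 (1968).

[DP] P. Dembowski and F. Piper, Quasiregular collineation groups of finite projective planes, *Math. Z.* 99 (1967).

[Gl] D. Gluck, A note on permutation polynomials and finite geometries, *Discrete Math.* 80 (1990).

[Hi] Y. Hiramine, A conjecture on affine planes of prime order, *J. Combin. Theory Ser. A* 52 (1989).

[Jo] N. L. Johnson, Projective planes of prime order $p$ that admit collineation groups of order $p^2$, *J. Geom.* 30 (1987).

[JR] D. Jungnickel and M. J. de Resmini, Another case of the prime power conjecture for finite projective planes, *Adv. Geom.* 2 (2002).

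[La] J. Lawrence, Finite unions of closed subgroups of the $n$-dimensional torus, in *Applied Geometry and Discrete Mathematics*, DIMACS Series 4, Amer. Math. Soc., 1991.

[LS] J. J. Low and B. Schmidt, Projective planes with abelian collineation groups of type (F) are Desarguesian, arXiv:2611.20974.

[MP] S. L. Ma and A. Pott, Relative difference sets, planar functions, and generalized Hadamard matrices, *J. Algebra* 175 (1995).

[Pal] M. Pal, Toward a classification of differentially 3-uniform power mappings over $\mathbb F_{p^2}$ and $\mathbb F_{p^3}$, arXiv:2611.31199.

[Pan] G. Panella, Caratterizzazione delle quadriche di uno spazio (tridimensionale) lineare sopra un corpo finito, *Boll. Un. Mat. Ital.* 10 (1955).

[RS] L. Rónyai and T. Szőnyi, Planar functions over finite fields, *Combinatorica* 9 (1989).

[Zi] M. E. Zieve, Planar functions and perfect nonlinear monomials over finite fields, *Des. Codes Cryptogr.* 75 (2015).
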